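\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmintr}{Theorem}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rmd}{\mathrm d}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Smooth convex billiards with positive metric entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Prompted by the solution of Herman's entropy conjecture
by Berger and Turaev,
we consider billiards in planar tables
with smooth boundary of positive curvature.
We prove that every ellipse, the circle included,
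is a $C^{\infty}$-limit of such tables
whose billiard map has positive Liouville entropy.

Small bumps in the boundary are treated as plugs,
each described by a symplectic monodromy and an action function.
Potential wells balance the actions of eight saddles.
A fixed point argument then closes
the separatrices that bound a stochastic island.
\end{abstract}

\maketitle


\section{Introduction}

Berger and Turaev \cite{bt19} proved that the identity of the disc
is a $C^{\infty}$-limit of area-preserving maps with positive metric entropy.
Most of the work in their proof is done by shears,
that is, by functions of one variable.
The boundary of a planar billiard offers this kind of freedom and no more.
We show that it is enough.

By a {\bf table} we mean a compact convex domain in $\R^2$
whose boundary is $C^{\infty}$ and has positive curvature everywhere.
Its billiard map preserves the area form $\rmd s\wedge\rmd p$,
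where $s$ is arc length and $p$ is the tangential component of the unit velocity.
The {\bf metric entropy} of the table
is the entropy with respect to this measure.
By Pesin's formula \cite{pes77}, it is positive if and only if
a set of positive area has a positive Lyapunov exponent.

No table is ergodic, because of Lazutkin's caustics \cite{laz73}.
The convex domains known to have positive metric entropy,
from Bunimovich's stadium \cite{bun79}
to the examples of Wojtkowski \cite{woj86} and Donnay \cite{don91},
have a boundary that is only piecewise smooth.
Generic tables have positive {\it topological} entropy,
see \cite{bddgt24} and the references there,
but the horseshoes behind this result have area zero.
Whether a smooth convex billiard can have positive metric entropy
is a long-standing problem, see Gutkin's survey \cite{gut12}.
To our knowledge no example was known.

For geodesic flows the corresponding question has been answered.
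Burago and Ivanov \cite{bi16} found Finsler examples near the round four-sphere,
and Riemannian examples near the round two-sphere
appeared recently in \cite{sphere}.
There one may perturb by functions of at least two variables.
A deformation of a table is a function of one variable,
and it acts on all rays that hit the deformed arc.
So one cannot expect to prescribe a return map on an open set.

Our use of action functions resembles that
of Buck, Schmidt and Zehmisch \cite{bsz26},
from whom we borrow the potential wells.
They describe a piece of a flow without trapped orbits
by its {\bf monodromy data},
an exact symplectic map together with an action function,
read as a strict contactomorphism of the contactisation
\cite[Sections~3.2 and 3.3]{bsz26}.
A condition on the action is then met by inserting a {\bf potential well},
which shifts the action on an open set without moving its points
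\cite[Section~4.4]{bsz26}.
For us the pieces are reflections in small bumps.
The action functions allow us to design a bump
that sends one given curve of rays exactly to another
and still has compact support.
This requires certain saddles to have equal actions,
which we arrange by potential wells.

The source of entropy is the stochastic island of \cite{bt19},
recalled in Theorem \ref{thm:island}.
It survives every small perturbation
under which its eight boundary separatrices do not split.
Proposition \ref{prop:renorm} and Lemma \ref{lem:words} show
that the island map is approximated by return maps
of tables close to an ellipse.
Theorem \ref{thm:closing} closes the separatrices exactly,
using bumps alone.
The outcome is:

\begin{thmintr}
\label{thmintr:entropy}
Every $C^{\infty}$-neighbourhood of an ellipse, possibly a circle,
contains the boundary of a centrally symmetric table
with positive metric entropy.
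If the ellipse is not a circle,
this boundary can be chosen to agree with the ellipse
outside any given neighbourhood of the two ends of the major axis.
\end{thmintr}

The proof is completed in Section \ref{sec:entropy}.
The general plan, to approximate the island and then restore its boundary,
is that of \cite{bt19}.
Renormalisation along a homoclinic loop goes back to \cite{gts07},
and Callis \cite{cal22} carried such arguments over to billiards.
The new step is Theorem \ref{thm:closing}.
In \cite[Proposition~2.2]{bt19} the separatrices are closed
by an exact shear of finite smoothness,
and a further perturbation \cite[Proposition~2.5]{bt19} gives a $C^{\infty}$ map.
A reflection is not a shear,
and general smoothing perturbations are not available for billiards.
Instead we let each bump cross one separatrix quickly and all others slowly.
Its side effects are then contracting in every derivative of high order.


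\section{Monodromy of mirrors}

All maps are considered on fixed compact sets.
We write $\|f\|_k=\max_{l\leq k}\sup|f^{(l)}|$
and take the maximum over the components of a tuple.


\subsection{Action lifts}

Equip $\R\times\R^2$ with the contact form $\rmd b-y\,\rmd x$.
Let $G$ be a symplectic embedding of a disc into $\R^2$,
and let $f$ be a primitive of $G^*(y\,\rmd x)-y\,\rmd x$.
The monodromy data $(G,f)$ define a strict contact embedding
\[
\hat G(b,z)=\big(b+f(z),G(z)\big)\,,
\]
a {\bf lift} of $G$.
The {\bf action} of a fixed point $P$ is $f(P)$.
Differences of actions do not depend on the lift.
A Legendrian curve of the form $\{b=u(x),\ y=u'(x)\}$
is identified with its {\bf eikonal} $u$.


\subsection{Reflections}
\label{subsec:reflections}

A {\bf medium} is a pair $H=(H^+,H^-)$ of smooth functions of $(x,a,y)$
close to the {\bf flat} medium $(\frac12,-\frac12)$.
A {\bf mirror} is a graph $a=\psi(x)$,
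where the {\bf profile} $\psi$ is smooth and has compact support.

The {\bf reflection} $\hat K_{\psi}$ is defined as follows.
Start at $(b,x,y)$ on the level $a=0$.
Follow the characteristic of the equation
$\partial_aU=H^+(x,a,\partial_xU)$ up to the mirror,
transporting $b$ by $\rmd b=y\,\rmd x+H^+\rmd a$.
There replace $y$ by the solution $\bar y$ of
\[
y+\psi'(x)\,H^+\big(x,\psi(x),y\big)
=\bar y+\psi'(x)\,H^-\big(x,\psi(x),\bar y\big)\,.
\]
Then follow the characteristic of $H^-$ back to $a=0$.
For profiles in a bounded set this is well defined
once $H$ is close enough to flat.

Transport along characteristics preserves
$\rmd b-y\,\rmd x-H^{\pm}\rmd a$,
and the jump identifies the restrictions of these two forms to the mirror.
So $\hat K_{\psi}$ is a strict contactomorphism,
and it lifts a symplectic map $K_{\psi}$.
It is the identity, also in the coordinate $b$,
wherever $x\notin\supp\psi$.
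Moreover, $K_{\psi}$ is $C^2$-close to $\id$ if $\|\psi\|_3$ is small.
In the flat medium,
\[
\hat K_{\psi}(b,x,y)=\big(b+\psi(x),x,y+\psi'(x)\big)\,,
\]
and we write $S_{\psi}$ for the shear $K_{\psi}$.

Given eikonals $u^{\pm}$, let $U^{\pm}$ solve
$\partial_aU^{\pm}=H^{\pm}(x,a,\partial_xU^{\pm})$
with $U^{\pm}(x,0)=u^{\pm}(x)$.
By construction, $\hat K_{\psi}$ maps $u^+$ to $u^-$ if and only if
\begin{equation}
\label{eq:match}
U^+\big(x,\psi(x)\big)=U^-\big(x,\psi(x)\big)\,.
\end{equation}
This is the classical condition of equal optical length.
The {\bf weight} $w=H^+-H^-$ is the $a$-derivative of $U^+-U^-$,
and it is close to $1$.
Hence, for nearby curves $u^+$ and $u^-$,
equation \eqref{eq:match} determines a unique smooth function $\psi$.


\subsection{Transport of jets}

Send a Legendrian curve through a finite chain
of strict contactomorphisms and reflections.
Assume that it is a graph over $x$ at each reflection and at the end,
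where it has eikonal $u$.
The ray that ends at $x$ meets the $r$-th mirror, of profile $\psi_r$,
at a point $x_r=x_r(x)$ with weight $w_r$.

\begin{lem}[Variation of the eikonal]
\label{lem:jets}
For $k\geq2$, the $k$-jet of $u$ at the end of a ray
is a smooth function of the initial point of the ray
and of the $k$-jets of the $\psi_r$ at the $x_r$.
A variation $\dot\psi_r$ of the profiles gives
\begin{equation}
\label{eq:variation}
\dot u(x)=\sum_rw_r\,\dot\psi_r(x_r)\,.
\end{equation}
For $k\geq3$, the derivative $u^{(k)}(x)$ is an affine function
of the numbers $\psi_r^{(k)}(x_r)$,
with coefficients $w_r\,(\rmd x_r/\rmd x)^k$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:match}
and the implicit function theorem.
For a family of Legendrian curves,
evaluate the contact form on the variation field.
The result is a function on the curve, equal to $\dot u$ for a graph.
Strict contactomorphisms preserve this function,
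and $\dot U^{\pm}$ is constant along characteristics.
Differentiating \eqref{eq:match} shows
that a reflection adds $w_r\dot\psi_r(x_r)$.
This proves \eqref{eq:variation}.

Now vary $\psi_r$ near $x_r$ by multiples of $(\,\cdot-x_r)^k$, where $k\geq3$.
This leaves all $2$-jets along the chosen ray unchanged,
hence also $x_r$, $w_r$ and $\rmd x_r/\rmd x$.
The last claim is the $k$-th derivative of \eqref{eq:variation}.
\end{proof}


\section{Closing the separatrices}


\subsection{The stochastic island}

We use the following result from
\cite[Section~2, Proposition~2.1 and Remark~2.3]{bt19}.

\begin{thm}[Berger--Turaev]
\label{thm:island}
There are a smooth area-preserving diffeomorphism $\check F$
of a closed disc $D\subset\R^2$
and an invariant domain in the interior of $D$,
bounded by four disjoint smooth circles,
with the following properties.
\begin{enumerate}
\item[(a)]
The $i$-th circle consists of two hyperbolic fixed points $P_i,Q_i$
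and two invariant arcs contained in $W^u(P_i)\cap W^s(Q_i)$.
\item[(b)]
Let $F\colon D\to\R^2$ be area-preserving
and sufficiently $C^2$-close to $\check F$.
Suppose that the invariant manifolds of the continued fixed points
again form four such circles, $C^2$-close to the original ones.
Then every point of the domain they bound
has a positive maximal Lyapunov exponent under $F$.
\end{enumerate}
\end{thm}

We call $P_i,Q_i$ the {\bf saddles} and the eight open arcs the {\bf separatrices}.
After a rotation the saddles have distinct $x$-coordinates.
Parametrise each separatrix $L$ by a diffeomorphism $\gamma_L\colon\R\to L$ with
\[
\check F\big(\gamma_L(t)\big)=\gamma_L(t+1)\,.
\]
The action difference of $P_i$ and $Q_i$ is the integral of
$\check F^*(y\,\rmd x)-y\,\rmd x$ over a separatrix.
It vanishes because the separatrix is invariant.


\subsection{Slow crossings}

Fix a smooth function $\chi\colon\R\to[0,1]$
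with support in $[-0.4,0.4]$ and equal to $1$ on $[-0.3,0.3]$.
Choose $C_{\chi}\geq1$ with $\|\chi f\|_3\leq C_{\chi}\|f\|_3$,
and fix an integer
\[
N\geq100\,C_{\chi}\,.
\]

\begin{lem}[Charts]
\label{lem:charts}
For each separatrix $L$ and each $t_*\in\{0,\frac12\}$
there is a symplectic embedding $h\colon D\to\R^2$
whose band $h^{-1}\{|x|\leq1\}$ has the following properties.
\begin{enumerate}
\item[(a)]
It contains no saddle.
\item[(b)]
It meets $L$ in one arc, on which $x\circ h\circ\gamma_L(t)=t-t_*$.
\item[(c)]
It meets every other separatrix $L'$ in at most one arc,
on which $x\circ h\circ\gamma_{L'}(t)=\pm t/N$.
\end{enumerate}
\end{lem}

\begin{proof}
One of the four circles surrounds the other three.
Choose a properly embedded arc in $D$
that crosses both separatrices of the outer circle
and both separatrices of the circle containing $L$,
each once and transversely,
and that has no other points on the circles.
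Map $D$ by an orientation-preserving diffeomorphism
to the disc of radius $2$,
so that a thin band around the arc becomes $\{|x|\leq1\}$
and $x$ increases along $L$.

Any two equally oriented parametrised compact arcs in a separatrix
are related by a compactly supported isotopy of the separatrix.
Extend such isotopies to $D$, preserving the circles.
Precomposing with them gives (b) and (c).
The area form of $D$ now reads $\rho\,\rmd x\wedge\rmd y$ with $\rho>0$.
Replacing $y$ by $\int_0^y\rho(x,y')\,\rmd y'$
makes the map symplectic and does not change $x$.
\end{proof}

Enumerate these charts as $h_1,\ldots,h_{16}$.
Each separatrix has two {\bf own} charts, called $A$ for $t_*=0$
and $B$ for $t_*=\frac12$, and fourteen {\bf foreign} ones.
A symplectic embedding of a closed disc into $\R^2$
extends to a compactly supported Hamiltonian diffeomorphism.
We extend $\check F$ and the $h_j$ in this way.


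\subsection{Mirror systems}

A {\bf system} $\GG$ consists of symplectic embeddings
$G_0,\ldots,G_{16}$ and media $H_1,\ldots,H_{16}$.
The domain of $G_0$ is a fixed disc around $D$,
and that of $G_j$ is a fixed disc around $h_j(D)$.
For profiles $\psi=(\psi_1,\ldots,\psi_{16})$
with support in $[-0.4,0.4]$ set
\[
F_{\psi}=G_{16}\circ K_{\psi_{16}}\circ G_{15}\circ\cdots\circ
G_1\circ K_{\psi_1}\circ G_0\,,
\]
where $K_{\psi_j}$ is taken in the medium $H_j$.
The {\bf model} $\GG^*$ has flat media and
\[
G_0^*=h_1\,,\qquad
G_j^*=h_{j+1}\circ h_j^{-1}\quad(1\leq j\leq15)\,,\qquad
G_{16}^*=\check F\circ h_{16}^{-1}\,.
\]
For the model, $F_0=\check F$.

For $\GG$ near $\GG^*$ we keep the names $P_i,Q_i$ for the saddles of $F_0$.
By Lemma \ref{lem:charts} (a), the lift of $F_{\psi}$
agrees with that of $F_0$ near the saddles.
So the saddles, their actions and their local invariant manifolds
do not depend on $\psi$.
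The four differences between the actions of $P_i$ and $Q_i$
form the {\bf action defect} of $\GG$, a vector in $\R^4$.

\begin{thm}[Closing]
\label{thm:closing}
For every sufficiently small $\delta>0$
there is a $C^{\infty}$-neighbourhood $\UU$ of $\GG^*$
with the following property.
For each $\GG\in\UU$ with action defect zero
there are smooth profiles $\psi$ with $\|\psi\|_3\leq\delta$
such that all eight separatrices persist
as heteroclinic connections of $F_{\psi}$.

If $\GG$ ranges in a $C^{\infty}$-bounded set,
then $\psi$ can be chosen in a $C^{\infty}$-bounded set.
\end{thm}

The proof occupies the next two subsections.
Throughout, $\|\psi\|_3\leq\delta$,
the number $\delta$ is small in terms of $N$ and the charts,
and $\GG$ is close to $\GG^*$ and has action defect zero.


\subsection{One separatrix}
\label{subsec:one}

Let $L$ be a separatrix from $P$ to $Q$.
Keep its fourteen foreign profiles fixed.
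We construct own profiles $\phi_A,\phi_B$ for which $L$ persists.

Since the action defect vanishes, we can choose the lift of $F_{\psi}$
so that $P$ and $Q$ both have action zero.
Then every Legendrian lift of $W^u(P)$ or of $W^s(Q)$ is invariant.
We consider the compact pieces of these curves that are close to $L$.
Set
\[
I=[-0.45,0.45]\,.
\]
At an own mirror, the unstable curve just before the reflection
has an eikonal $u^+$ near $I$.
The stable curve just after the reflection has an eikonal $u^-$ near $I$.
By Lemma \ref{lem:charts} (b), an orbit close to $L$
meets an own mirror over $I$ at most once.
Hence $u^{\pm}$ do not depend on the profile of that mirror.

{\it First mirror.}
Set both own profiles equal to zero.
Translate the lift of $W^s(Q)$ vertically so that $u^+(0)=u^-(0)$ at $A$.
Let $a_A\colon I\to\R$ be the solution of \eqref{eq:match} at $A$.
Then $a_A(0)=0$.
Put
\[
\phi_A=\chi\,a_A\,.
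\]
With this profile at $A$, the two Legendrian curves coincide
along the rays that meet $A$ over $[-0.3,0.3]$.
By invariance they coincide near $\gamma_L(t)$
whenever $t$ has distance at most $0.28$ from $\Z$.

{\it Second mirror.}
Keep $\phi_A$ and the two lifts.
Let $a_B\colon I\to\R$ be the solution of \eqref{eq:match} at $B$.
In this chart $t=x+\frac12$.
So $u^+=u^-$ on both components of $I\cap\{|x|\geq\frac14\}$,
and $a_B$ vanishes there.
This is where the equality of actions is used.
Let $\phi_B$ be the extension of $a_B$ by zero.

With $\phi_B$ in place,
the curves coincide along all rays that meet $B$ over $I$.
This covers $t\in[0.1,0.9]$.
The orbits with $|t|\leq0.2$ miss the support of $\phi_B$,
so the curves still coincide along them.
These ranges cover a fundamental domain, and hence $L$ persists.

Carrying this out for each of the eight separatrices,
always with the foreign profiles taken from $\psi$,
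gives sixteen new profiles $\TT(\psi)$.
The map $\TT$ is continuous in the $C^{\infty}$-topology.
If $\TT(\psi)=\psi$, then all separatrices persist for $F_{\psi}$.


\subsection{All separatrices}

We estimate the functions $a_A$ and $a_B$ of a separatrix $L$.
Consider the incoming and the outgoing ray at the point $(x,a_A(x))$.
Follow them to the local invariant manifolds,
which takes a bounded number of steps.
Index their reflections in foreign mirrors by $r$,
and write $\psi_r$ for the profile met at the point $x_r$.
By Lemma \ref{lem:charts} (c),
the model orbit passes each foreign mirror over $I$ at most $N$ times.
So on every short interval of values of $x$
we can use a fixed list of at most $14N$ indices $r$.
In the model with $\psi=0$ we have $\rmd x_r/\rmd x=\pm1/N$ and $w_r=1$.

Apply Lemma \ref{lem:jets} forwards to $u^+$ and backwards to $u^-$.
By \eqref{eq:match},
each derivative $a_A^{(k)}(x)$ with $k\geq1$
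is a smooth function of $x$, of $a_A(x)$
and of the $k$-jets of the $\psi_r$ at the $x_r$.
With the lifts of the local manifolds held fixed,
the first variation is
\begin{equation}
\label{eq:avar}
\dot a_A(x)=-\sum_r\frac{w_r}{w}\,\dot\psi_r(x_r)\,.
\end{equation}
The same holds for $a_B$, with at most one further term.
That term comes from the reflection in $\phi_A$ at a point $x_A$,
and in the model $\rmd x_A/\rmd x=1$.

\begin{lem}[Low derivatives]
\label{lem:low}
If $\delta$ is small and $\GG$ is close enough to $\GG^*$, depending on $\delta$,
then $\|\psi\|_3\leq\delta$ implies $\|\TT(\psi)\|_3\leq\delta$.
\end{lem}

\begin{proof}
Write $\mathcal E$ for any error bounded by $C\delta^2+\theta$,
where $C$ depends only on $N$, $\chi$ and the charts,
and $\theta\to0$ as $\GG\to\GG^*$, uniformly in $\psi$.

Let $l\in\{1,2,3\}$.
In the model, the smooth function that expresses $a_A^{(l)}(x)$
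does not depend on $a_A(x)$, and it vanishes when all the jets vanish.
Its linear part in the jets is the $l$-th derivative of \eqref{eq:avar}.
Taylor's formula therefore gives
\begin{equation}
\label{eq:taylor}
a_A^{(l)}(x)=-\sum_r(\pm N)^{-l}\,\psi_r^{(l)}(x_r)+\mathcal E\,.
\end{equation}
For $l=2,3$ the sum is at most $14\delta/N$ in absolute value.

For $l=1$ we replace each $x_r$ by its value in the model with $\psi=0$.
The points move by $O(\delta)+\theta$ and $|\psi_r''|\leq\delta$,
so this changes the sum only by $\mathcal E$.
The sum becomes $\Sigma'(x)$, where
\[
\Sigma(t)=\sum_j\sum_{m\in\Z}\psi_j\big(\pm(t+m)/N\big)
\]
and $j$ runs through the foreign charts whose band meets $L$.
The function $\Sigma$ is $1$-periodic and $|\Sigma''|\leq14\delta/N$.
Hence $|\Sigma'|\leq14\delta/N$ as well.
Since $a_A(0)=0$, we get
\[
\|\phi_A\|_3\leq C_{\chi}\|a_A\|_3\leq14\,C_{\chi}\delta/N+\mathcal E\,.
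\]

For $a_B$, formula \eqref{eq:taylor} holds
with the additional term $-\phi_A^{(l)}(x_A)$,
and $a_B$ vanishes at the ends of $I$.
Thus
\[
\|\phi_B\|_3\leq14\,(1+C_{\chi})\,\delta/N+\mathcal E
\leq0.28\,\delta+\mathcal E\,.
\]
Choose first $\delta$ and then $\GG$ so that the errors are below $\delta/2$.
\end{proof}

\begin{lem}[High derivatives]
\label{lem:high}
In the situation of Lemma \ref{lem:low}, for every $k\geq4$,
\[
\sup\big|\TT(\psi)^{(k)}\big|
\leq\tfrac12\sup\big|\psi^{(k)}\big|+C_k\,.
\]
Here $C_k$ depends only on a bound for $\|\psi\|_{k-1}$
and on bounds for finitely many derivatives of $\GG$.
\end{lem}

\begin{proof}
The weights and the slopes $\rmd x_r/\rmd x$
depend only on $2$-jets, so they are close to their model values.
We may assume, independently of $k$, that
\[
|w_r/w|\leq2\,,\qquad
|\rmd x_r/\rmd x|\leq2/N\,,\qquad
|\rmd x_A/\rmd x|\leq2\,.
\]
Set $M=\sup|\psi^{(k)}|$.
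By the last claim of Lemma \ref{lem:jets} and by \eqref{eq:avar},
$a_A^{(k)}(x)$ is affine in the $\psi_r^{(k)}(x_r)$,
with coefficients $-(w_r/w)(\rmd x_r/\rmd x)^k$.
The constant term is a smooth function of lower jets.
It is bounded as stated, and so are the lower derivatives of $a_A$.
As $0\leq\chi\leq1$, we obtain
\[
\big|\phi_A^{(k)}\big|\leq28N(2/N)^kM+C_k\,.
\]
In the same way, with a larger $C_k$,
\[
\big|\phi_B^{(k)}\big|
\leq28N(2/N)^kM+2\cdot2^k\sup\big|\phi_A^{(k)}\big|+C_k
\leq84N(4/N)^kM+C_k\,.
\]
For $N\geq100$ and $k\geq4$ the coefficient of $M$ is less than $\frac12$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:closing}}]
Set $R_3=\delta$.
For $k\geq4$ define $R_k=2C_k$ inductively,
where $C_k$ belongs to the bound $\max(R_3,\ldots,R_{k-1})$.
Let $\KK$ be the set of all smooth $\psi$ with support in $[-0.4,0.4]$,
with $\|\psi\|_3\leq\delta$,
and with $\sup|\psi^{(k)}|\leq R_k$ for all $k\geq4$.
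This set is non-empty and convex.
It is compact in $C^{\infty}$ by the Arzel\`a--Ascoli theorem.
Lemmas \ref{lem:low} and \ref{lem:high} give $\TT(\KK)\subset\KK$.
The Schauder--Tychonoff theorem provides a fixed point,
which closes all separatrices by Section \ref{subsec:one}.
The numbers $R_k$ can be chosen uniformly on bounded sets of systems.
\end{proof}


\section{Elliptic renormalisation}


\subsection{The focal loop}
\label{subsec:loop}

Consider an ellipse that is not a circle and has major semi-axis $1$.
Let $d(s)$ be the distance from the centre to the tangent line at $s$.
The billiard map preserves the Joachimsthal integral
\[
J=\frac{\sqrt{1-p^2}}{d(s)}\,,
\]
see \cite[Chapter~4]{tab05}.
We divide by the central symmetry
and denote the induced map by $\beta$.
The major axis becomes a fixed point,
and it is a non-degenerate saddle of $J$ with value $1$.
The {\bf focal loop}
\[
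\Gamma=\Big\{p=p_0(s):=\sqrt{1-d(s)^2}\Big\}
\]
is homoclinic to this point.
The levels of $J$ above $\Gamma$ are closed invariant graphs over the boundary.
The rays of $\Gamma$ pass through a focus,
and a fixed point of $\beta$ is a chord through the centre.
So the saddle is the only fixed point on $\Gamma$.

The map $\beta$ commutes with the Hamiltonian flow of $J$.
In a flow box along $\Gamma$ it is therefore a shift
by a time that depends smoothly on $J$ and is non-zero.
Replace $J$ by a suitable function $E$ of $J$
that vanishes on $\Gamma$ and is positive above it.
We obtain coordinates $(t,E)$, for $|t|\leq3$ and small $|E|$, with
\[
\rmd s\wedge\rmd p=\rmd t\wedge\rmd E\,,\qquad
\beta(t,E)=(t+\varsigma,E)\,,
\]
where $\varsigma=\pm1$ is a fixed sign.
This flow box can be placed arbitrarily close to the saddle.

Let $\Pi(E)$ be the period of the flow of $E$ on a small level $E>0$.
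By the isochore Morse lemma \cite{cv79},
\[
\Pi(E)=-\mu_0(E)\log E+\mu_1(E)
\]
with functions $\mu_0,\mu_1$ that are smooth at $0$, and $\mu:=\mu_0(0)>0$.
Consequently,
\begin{equation}
\label{eq:log}
\Pi(\varepsilon e)-\Pi(\varepsilon)\longrightarrow-\mu\log e
\qquad(\varepsilon\to0)
\end{equation}
in $C^{\infty}$ on compact subsets of $\{e>0\}$.
On the whole closed level, $\beta$ is the time-$\varsigma$ map of the flow.
An orbit that goes round once and returns to the box thus satisfies
\begin{equation}
\label{eq:return}
\beta^k(t,E)=\Big(t+\varsigma\big(k-\Pi(E)\big),E\Big)\,.
\end{equation}


\subsection{Bumps at Poncelet vertices}

Fix $n\geq2$.
For large integers $k$ choose $\varepsilon=\varepsilon_k\to0$ with
\[
\Pi(\varepsilon)=k-1/n\,,
\]
and set $t_l=\varsigma l/n$ for $l=0,\ldots,n-1$.
By \eqref{eq:return}, the points $(t_l,\varepsilon)$ lie on one periodic orbit.
It passes from each of them to the next in $k$ steps,
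and from the last to the first in $k-1$ steps.

Let $t(s)$ be the coordinate $t$ along $\Gamma$, so that $t'(s)>0$.
For $\sigma>0$ the $l$-th {\bf vertex chart} is
\[
x=\frac{t(s)-t_l}{\sigma}\,,\qquad
y=\frac{\mu}{\sigma\varepsilon}
\left(\frac{p-p_0(s)}{t'(s)}-\varepsilon\right).
\]
In this chart $\rmd s\wedge\rmd p=\eta\,\rmd x\wedge\rmd y$
with $\eta=\sigma^2\varepsilon/\mu$.
Let $q_l$ be the value of $\sqrt{1-p_0^2}$ at $t_l$.
Given profiles $V_0,\ldots,V_{n-1}$,
move the boundary near the $l$-th vertex, and near its antipode,
along the outer normal by
\begin{equation}
\label{eq:bump}
\frac{\eta}{2q_l}\,V_l(x)\,.
\end{equation}
Let the profiles range in a $C^{\infty}$-bounded set
with supports in a fixed interval, and fix a small $\sigma$.
Then \eqref{eq:bump} tends to zero in $C^{\infty}$ as $k\to\infty$.
In particular, the deformed curve bounds a table for large $k$.
Write
\[
T(x,y)=(x+\varsigma y,y)\,.
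\]

\begin{prop}[Renormalisation]
\label{prop:renorm}
Fix a compact subset of the $0$-th vertex chart.
For small $\sigma$ and large $k$,
the $(nk-1)$-st iterate of the deformed billiard map,
taken modulo the central symmetry, is given on this set by
\[
T_{n-1}\circ K_{V_{n-1}}\circ\cdots\circ T_0\circ K_{V_0}\,.
\]
The symplectic maps $T_l$ and the media of the reflections
do not depend on the profiles.
For fixed $\sigma$ they converge in $C^{\infty}$ on compact sets as $k\to\infty$.
As $\sigma\to0$, the limits converge to $T$ and to the flat medium, respectively.
\end{prop}

\begin{proof}
We describe incoming and outgoing lines near a vertex
by the coordinates $(s,p)$ of their crossing with the ellipse.
Let $\varrho$ be the outer normal distance and $\kappa$ the curvature.
The eikonal $W(s,\varrho)$ of a family of incoming $(+)$
or outgoing $(-)$ rays solves
\[
\partial_{\varrho}W=
\pm\sqrt{1-(1+\kappa\varrho)^{-2}(\partial_sW)^2}\,.
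\]
The law of reflection says that the two eikonals
have the same derivative along the deformed boundary.
Substitute
\[
\varrho=\frac{\eta a}{2q_l}\,,\qquad
W=W_0(s)+\eta\,U(x,a)\,,\qquad
W_0'=p_0+\varepsilon t'\,.
\]
Then $y=\partial_xU$ on $\{a=0\}$,
the boundary becomes the mirror $a=V_l(x)$,
and the equations take the form $\partial_aU=H^{\pm}(x,a,\partial_xU)$.
So the bounce is the reflection $K_{V_l}$.
As $k\to\infty$, the functions $H^{\pm}$ tend to
$\pm\sqrt{1-p_0^2}/(2q_l)$, evaluated at $t=t_l+\sigma x$.
This tends to $\pm\frac12$ as $\sigma\to0$.

After this bounce the orbit has $E=\varepsilon(1+O(\sigma))$.
Until it reaches the next vertex chart,
its points in the flow box lie within $O(\sigma)$
of $\frac1n\Z\setminus\{t_0,\ldots,t_{n-1}\}$ in the coordinate $t$.
The levels of $E$ are graphs over the boundary,
so the orbit misses all bumps if $\sigma$ is small.
Hence $T_l$ is an iterate of $\beta$, written in two vertex charts.

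The symplectic coordinates $t(s)$ and $(p-p_0)/t'$
agree with $t$ and $E$ on $\Gamma$.
They therefore differ from them by $O(E)$ and $O(E^2)$, respectively.
After rescaling, this difference tends to zero in $C^{\infty}$ with $\varepsilon$.
By \eqref{eq:log} and \eqref{eq:return}, $T_l$ tends to
\[
(x,y)\longmapsto
\Big(x+\varsigma\,\frac{\mu}{\sigma}
\log\Big(1+\frac{\sigma y}{\mu}\Big),\,y\Big)
\]
as $k\to\infty$.
This map tends to $T$ as $\sigma\to0$.
\end{proof}


\subsection{Words}

A {\bf word} is a finite composition of maps $T\circ S_V$ with $V\in C^{\infty}(\R)$.
The functions $V$ are its {\bf letters}.
The next lemma is a form of Turaev's approximation theorem \cite{tur03}.

\begin{lem}[Approximation]
\label{lem:words}
Let $G$ be a compactly supported Hamiltonian diffeomorphism of $\R^2$.
Then $G\circ T^{-1}$ is a limit of words,
in $C^{\infty}$ on compact sets.
\end{lem}

\begin{proof}
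For $V_*=-\varsigma x^2$ the linear map $X=T\circ S_{V_*}$
has trace zero, so $X^4=\id$.
Hence $S_V=X^3\circ T\circ S_{V_*+V}$
and $T^{-1}=S_{V_*}\circ X^3$ are words,
and the words form a group.
This group contains the linear shears $S_{cx^2}$
and their conjugates by $T$, which generate $\mathrm{SL}_2(\R)$.
So it contains the Hamiltonian flow of every function of a linear form.

Approximate a Hamiltonian of $G$, on a large disc,
by one that is piecewise constant in time and polynomial in space.
Every polynomial is a sum of functions of linear forms.
By the product formula for flows,
which converges with all derivatives,
$G$ is a limit of words.
\end{proof}


\section{Positive entropy}
\label{sec:entropy}


\subsection{Potential wells}
\label{subsec:wells}

The saddles of $\check F$ have distinct $x$-coordinates.
For $i=1,\ldots,4$ choose a profile $W_i$
that equals $1$ near the $x$-coordinate of $P_i$
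and vanishes near those of the seven other saddles.
For $c\in\R^4$ set
\[
W_c=\sum_ic_iW_i\,.
\]
The shear $S_{W_c}$ is the identity near all saddles.
Its lift adds $c_i$ to the action of $P_i$
and leaves the action of $Q_i$ unchanged.
Let $\GG^c$ be the model with $G_0^*$ replaced by $G_0^*\circ S_{W_c}$.
Then $\GG^c$ has action defect $c$.

Given a neighbourhood $\UU$ of $\GG^*$,
choose $r>0$ such that $\GG^c$ lies in the interior of $\UU$ for $|c|\leq r$.
Suppose that a continuous family of systems $\tilde{\GG}^c$, $|c|\leq r$,
is uniformly close enough to the family $\GG^c$.
Then it lies in $\UU$,
and the action defect of $\tilde{\GG}^c$ has distance less than $r$ from $c$.
By Brouwer's theorem, the defect vanishes for some $c$.


\subsection{Assembling the table}

\begin{proof}[{\bf Proof of Theorem \ref{thmintr:entropy}}]
A circle is a limit of other ellipses,
so we may assume that the ellipse is not a circle.
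Place the flow box of Section \ref{subsec:loop}
over the given neighbourhood of the ends of the major axis.

Choose $\delta$ and $\UU$ as in Theorem \ref{thm:closing}.
Suppose that $\GG\in\UU$, that $\|\psi\|_3\leq\delta$,
and that the separatrices persist for $F_{\psi}$.
Then each new circle is the union of a compact arc of $W^u(P_i)$
and a compact arc of $W^s(Q_i)$.
Both $F_{\psi}$ and these arcs are $C^2$-close to those of $\check F$.
So, after shrinking $\delta$ and $\UU$,
Theorem \ref{thm:island} (b) applies to every such $F_{\psi}$.
Choose $r$ as in Section \ref{subsec:wells}.

By Lemma \ref{lem:words} there are words $Y_0,\ldots,Y_{16}$
such that $Y_j\circ T$ is as close to $G_j^*$ as we wish.
Cut off their letters outside a large interval,
which does not change the words on the compact sets in use.
List the following profiles in this order:
\[
W_c,\ \text{letters of }Y_0,\
\psi_1,\ \text{letters of }Y_1,\ \ldots,\
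\psi_{16},\ \text{letters of }Y_{16}\,.
\]
Let $n$ be the length of the list,
and use it as $V_0,\ldots,V_{n-1}$ in \eqref{eq:bump}.

By Proposition \ref{prop:renorm},
an iterate of the deformed billiard map
equals $F_{\psi}$ for a system $\tilde{\GG}^c$.
This system does not depend on $\psi$ and is continuous in $c$.
Choose the words accurately enough and then fix $\sigma$ small enough.
For all large $k$ the family $\tilde{\GG}^c$
is then as close to $\GG^c$ as Section \ref{subsec:wells} requires.
Moreover, it stays in a $C^{\infty}$-bounded set as $k\to\infty$.

For each large $k$ pick $c$ such that the action defect vanishes.
Theorem \ref{thm:closing} gives smooth profiles $\psi$
that close all separatrices
and are bounded in $C^{\infty}$, independently of $k$.
The deformation \eqref{eq:bump} therefore tends to zero in $C^{\infty}$.
For large $k$ it defines a centrally symmetric table
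in the prescribed neighbourhood of the ellipse.

By Theorem \ref{thm:island} (b),
the map $F_{\psi}$ has an invariant domain
on which the maximal Lyapunov exponent is positive.
The vertex chart multiplies area by a constant,
and the quotient by the central symmetry is a double covering.
So the billiard map has a positive exponent on a set of positive area.
By Pesin's formula its metric entropy is positive.
\end{proof}

\begin{rem}[Coexistence]
By \cite{laz73}, the tables of Theorem \ref{thmintr:entropy}
also have a set of invariant curves of positive area,
on which the exponents vanish.
Regular and chaotic motion thus both occur with positive probability.
The proof gives no useful lower bound for the entropy.
It does not produce real-analytic tables,
and it does not show that positive metric entropy
is dense among all tables.
\end{rem}


\end{document}
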